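\documentclass[12pt]{amsart}
\usepackage{amssymb,latexsym}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cc}{\mathbf{c}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\g}{\mathbf{g}}
\newcommand{\qq}{\mathbf{q}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\xx}{\mathbf{x}}
\newcommand{\yy}{\mathbf{y}}
\newcommand{\eps}{\varepsilon}
\newcommand{\edge}[1]{\mathrel{\overset{#1}{\text{---}}}}

\begin{document}

\title[Sign-coherence from the Laurent phenomenon]
{Sign-coherence from the Laurent phenomenon: an elementary approach to
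$\g$-vectors and $F$-polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Derksen, Weyman and Zelevinsky used quivers with potentials to prove, for
skew-symmetric exchange matrices, six conjectures of Fomin and Zelevinsky on
$\g$-vectors and $F$-polynomials. We deduce all six, for every
skew-symmetrizable exchange matrix, from the Laurent phenomenon by a short
induction. The idea is to restrict $F$-polynomials to the coordinate axes, where
they become powers of a single binomial. The proof uses no representation theory,
no scattering diagrams, and no positivity theorem.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
\label{sec:intro}

This paper gives an elementary proof of the main theorem of Derksen, Weyman and
Zelevinsky \cite[Theorem~1.7]{dwz2}. That theorem concerns the $\g$-vectors and
$F$-polynomials by which Fomin and Zelevinsky \cite{ca4} encoded cluster
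variables. Both are defined by explicit recurrences, and our proof stays with
these recurrences throughout.

Let us set up the notation. We denote by $\TT_n$ the $n$-regular tree in which the
edges at every vertex carry the labels $1,\dots,n$; an edge with label $k$ is
written $t \edge{k} t'$. An \emph{exchange matrix} is an integer $n\times n$
matrix $B=(b_{i,j})$ that is \emph{skew-symmetrizable}: $DB$ is skew-symmetric for
some diagonal matrix $D$ with positive diagonal entries $d_1,\dots,d_n$. Put
$[b]_+=\max(b,0)$. The \emph{mutation} $\mu_k(B)=(b'_{i,j})$ has the entries
\begin{equation}
\label{eq:B-mutation}
b'_{i,j}=
\begin{cases}
-b_{i,j} & \text{if $k\in\{i,j\}$;}\\
b_{i,j}+[b_{i,k}]_+[b_{k,j}]_+-[-b_{i,k}]_+[-b_{k,j}]_+ & \text{otherwise.}
\end{cases}
\end{equation}
An exchange matrix $B$ placed at a vertex $t_0$ determines, for all $t\in\TT_n$
and $\ell=1,\dots,n$, a \emph{$\g$-vector} $\g_{\ell;t}^{B;t_0}\in\Z^n$ and an
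\emph{$F$-polynomial} $F_{\ell;t}^{B;t_0}\in\Z[u_1,\dots,u_n]$; see
Section~\ref{sec:background}. We write $G_t^{B;t_0}$ for the matrix with columns
$\g_{1;t}^{B;t_0},\dots,\g_{n;t}^{B;t_0}$. A vector is \emph{sign-coherent} if it
does not have both a positive and a negative entry.

Here are the conjectures, numbered as in \cite{dwz2}.

\begin{conjecture}[{\cite[Conjecture~5.4]{ca4}}]
\label{con:constant}
The constant term of $F_{\ell;t}^{B;t_0}$ is $1$.
\end{conjecture}

\begin{conjecture}[{\cite[Conjecture~5.5]{ca4}}]
\label{con:top}
One of the monomials of $F_{\ell;t}^{B;t_0}$ is a multiple of all the others (so
it is the only one of maximal degree), and its coefficient is~$1$.
\end{conjecture}

\begin{conjecture}[{\cite[Conjecture~6.13]{ca4}}]
\label{con:signs}
Every row of $G_t^{B;t_0}$ is sign-coherent.
\end{conjecture}

\begin{conjecture}[{\cite[Conjecture~7.10(2)]{ca4}}]
\label{con:basis}
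The columns of $G_t^{B;t_0}$ are a $\Z$-basis of~$\Z^n$.
\end{conjecture}

\begin{conjecture}[{\cite[Conjecture~7.10(1)]{ca4}}]
\label{con:separate}
Let $t,t'\in\TT_n$, let $I,I'\subseteq\{1,\dots,n\}$ be nonempty, and let $a_i$
and $a'_j$ be positive integers with
$$\sum_{i\in I}a_i\,\g_{i;t}^{B;t_0}=\sum_{j\in I'}a'_j\,\g_{j;t'}^{B;t_0}.$$
Then some bijection $\sigma:I\to I'$ satisfies
$$a_i=a'_{\sigma(i)},\qquad \g_{i;t}^{B;t_0}=\g_{\sigma(i);t'}^{B;t_0},\qquad
F_{i;t}^{B;t_0}=F_{\sigma(i);t'}^{B;t_0}\qquad(i\in I).$$
Thus, once $B$ and $t_0$ are fixed, a $\g$-vector determines its $F$-polynomial.
\end{conjecture}

\begin{conjecture}[{\cite[Conjecture~7.12]{ca4}}]
\label{con:transition}
If $t_0\edge{k}t_1$ and $B'=\mu_k(B)$, then
$\g_{\ell;t}^{B';t_1}=(g'_1,\dots,g'_n)$ is obtained from
$\g_{\ell;t}^{B;t_0}=(g_1,\dots,g_n)$ by the rule
\begin{equation}
\label{eq:g-rule}
g'_k=-g_k,\qquad g'_j=g_j+[b_{j,k}]_+g_k-b_{j,k}\min(g_k,0)\quad(j\neq k).
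\end{equation}
\end{conjecture}

We prove the following statement, whose skew-symmetric case is
\cite[Theorem~1.7]{dwz2}.

\begin{theorem}
\label{th:main}
Conjectures~\ref{con:constant}--\ref{con:transition} are true for every
skew-symmetrizable integer matrix~$B$.
\end{theorem}

\begin{remark}
The statement is known; what we offer is the proof. After the work of Fu and
Keller \cite{fk} on categorifiable cases, the skew-symmetric case was settled in
\cite{dwz2} through mutations of representations of quivers with potentials.
Other proofs in that case use cluster categories \cite{plamondon} or
Donaldson--Thomas theory \cite{nagao}. Gross, Hacking, Keel and Kontsevich
\cite{ghkk} treated skew-symmetrizable matrices by means of scattering diagrams,
and a version of their argument free of toric geometry is given in
\cite{nakanishi-book}. Li and Pan \cite{lp} developed an approach to
$F$-polynomials through a recursive construction of Newton polytopes. Nakanishi
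\cite[Section~4]{nakanishi-sync} pointed out the lack of a proof of sign-coherence
within the framework of \cite{ca4}, and we know of none prior to the present one.
\end{remark}

Our only inputs are the defining recurrences, the Laurent phenomenon, and the
separation formula for cluster variables. All of them are unconditional results of
\cite{ca1,ca4}, and they are also taken as background in \cite{dwz2}.

The proof rests on the formula
\begin{equation}
\label{eq:axis-intro}
F_{\ell;t}^{B;t_0}(0,\dots,0,u_k,0,\dots,0)=(1+u_k)^{[-g_k]_+},
\qquad (g_1,\dots,g_n)=\g_{\ell;t}^{B;t_0}.
\end{equation}
Suppose that the $\cc$-vectors, that is, the exponents of the $u_i$ in the
recurrence for $F$-polynomials, are sign-coherent at all vertices \emph{before}
$t$ on the path from $t_0$. On the $k$-th axis this recurrence then reduces to the
one for the $k$-th row of $G_t^{B;t_0}$. As a result, the left side of
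\eqref{eq:axis-intro} equals $(1+u_k)^{-\delta g_k}$, where $\delta\in\{0,1\}$
\emph{does not depend on $\ell$}. If $\delta=1$, then $g_k\le0$ for all $\ell$,
because $F$-polynomials are polynomials. If $\delta=0$, then $g_k\ge0$ for all
$\ell$, because the $F$-polynomials based at the $k$-th neighbor of $t_0$ are
polynomials too. So the rows of $G_t^{B;t_0}$ are sign-coherent. Finally, these
rows are the $\cc$-vectors at the \emph{end} of the reversed path, for the
transposed exchange matrices. We have gained one step, and induction on the length
of the path does the rest.

\begin{remark}
The closest earlier work is that of Nakanishi and Zelevinsky \cite{nz}, who
derived all the conjectures except Conjecture~\ref{con:separate} from the
\emph{assumption} that all $\cc$-vectors are sign-coherent.
Lemma~\ref{lem:duality} and the identity \eqref{eq:reversal} are theirs. So is the
device of treating separately the $\cc$-vectors that lie on a coordinate axis
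\cite[Section~3]{nz}. Lemma~\ref{lem:change} is a weak form of
\cite[Propositions~5.3, 6.8]{ca4}. The implication from sign-coherent
$\cc$-vectors to constant term~$1$ is in \cite[Proposition~5.6]{ca4}. Formula
\eqref{eq:axis-intro} can be read off, for skew-symmetric $B$, from
\cite[Theorem~5.1 and (9.1)]{dwz2}. The new point is that it can be proved one step
ahead of the sign-coherence of $\cc$-vectors, which removes the assumption of
\cite{nz}. For Conjecture~\ref{con:separate} we move the initial vertex as in
\cite[Section~9]{dwz2}, and finish by a degree count akin to the Newton polytope
argument of Cao \cite{cao}.
\end{remark}

Section~\ref{sec:background} states the facts that we quote and derives two formal
lemmas from them. The key step, Theorem~\ref{th:axis}, occupies
Section~\ref{sec:axes}. The induction is carried out in Section~\ref{sec:signs},
and Theorem~\ref{th:main} is deduced in Section~\ref{sec:applications}.

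\section{Background on seeds, $\g$-vectors and $F$-polynomials}
\label{sec:background}

We write $\e_1,\dots,\e_n$ for the standard basis of $\Z^n$, apply $[\,\cdot\,]_+$
to vectors entrywise, and abbreviate $\uu^{\qq}=u_1^{q_1}\cdots u_n^{q_n}$ and
$\uu^{-1}=(u_1^{-1},\dots,u_n^{-1})$. The superscripts $B;t_0$ are dropped when
they are clear.

Formula \eqref{eq:B-mutation} makes sense for $2n\times n$ matrices. Attach to
$t_0$ the $2n\times n$ matrix with upper block $B$ and lower block the identity,
and extend to all of $\TT_n$ by applying $\mu_j$ along each edge labeled $j$. The
matrix at $t$ has an upper block $B(t)=(b_{i,j}(t))$ and a lower block
$C_t=C_t^{B;t_0}$. The columns $\cc_{j;t}$ of $C_t$ are the \emph{$\cc$-vectors}.
Each $DB(t)$ is skew-symmetric; in particular $b_{j,j}(t)=0$.

The $\g$-vectors and $F$-polynomials start from $\g_{\ell;t_0}=\e_\ell$ and
$F_{\ell;t_0}=1$. Along an edge $t\edge{j}t'$ those with $\ell\ne j$ do not
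change, while
\begin{align}
\label{eq:g-rec}
\g_{j;t'}&=-\g_{j;t}+\sum_i[-\eps b_{i,j}(t)]_+\,\g_{i;t}-B\,[-\eps\cc_{j;t}]_+,\\
\label{eq:F-rec}
F_{j;t}F_{j;t'}&=\uu^{[-\eps\cc_{j;t}]_+}\prod_iF_{i;t}^{[-\eps b_{i,j}(t)]_+}
+\uu^{[\eps\cc_{j;t}]_+}\prod_iF_{i;t}^{[\eps b_{i,j}(t)]_+}.
\end{align}
Here $\eps=\pm1$ is arbitrary: the two choices give the same result. See
\cite[Propositions~5.1, 6.6 and (6.12)--(6.13)]{ca4}. By \eqref{eq:F-rec}, every
$F_{\ell;t}$ is \emph{subtraction-free}, that is, a ratio of two polynomials with
positive integer coefficients. The Laurent phenomenon takes the following form.

\begin{proposition}[{\cite[Propositions~3.6, 5.2]{ca4}}]
\label{pr:laurent}
Every $F_{\ell;t}$ lies in $\Z[u_1,\dots,u_n]$, and none of $u_1,\dots,u_n$
divides it.
\end{proposition}

Let $(\PP,\cdot,\oplus)$ be a semifield. A \emph{seed} $(\xx,\yy,B)$ consists of
an exchange matrix $B$, a tuple $\yy\in\PP^n$, and a tuple $\xx$ of free
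generators of a field of rational functions in $n$ variables over the fraction
field of $\Z\PP$. Its mutation at $k$ is the seed $(\xx',\yy',\mu_k(B))$ with
\begin{gather}
\label{eq:y-mutation}
y'_k=y_k^{-1},\qquad y'_j=y_j\,y_k^{[b_{k,j}]_+}(1\oplus y_k)^{-b_{k,j}}\quad(j\ne k),\\
\label{eq:x-mutation}
x'_k=\frac{y_k\prod_ix_i^{[b_{i,k}]_+}+\prod_ix_i^{[-b_{i,k}]_+}}{(1\oplus y_k)\,x_k},
\qquad x'_j=x_j\quad(j\ne k).
\end{gather}
Mutation is involutive. Hence a seed at $t_0$ spreads to a seed at each
$t\in\TT_n$, whose first component is denoted $(x_{1;t},\dots,x_{n;t})$.

\begin{proposition}[{\cite[Proposition~3.9, Corollary~6.3]{ca4}}]
\label{pr:separation}
Put $\hat y_j=y_j\prod_ix_i^{b_{i,j}}$. Under a mutation, the tuple $\hat\yy$
changes by \eqref{eq:y-mutation} with $\oplus$ replaced by $+$. If $(\xx,\yy,B)$
is the seed at $t_0$, then
$$x_{\ell;t}=\xx^{\g_{\ell;t}^{B;t_0}}\,
\frac{F_{\ell;t}^{B;t_0}(\hat\yy)}{F_{\ell;t}^{B;t_0}|_\PP(\yy)},$$
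where the denominator is the element of $\PP$ obtained by evaluating a
subtraction-free expression for $F_{\ell;t}^{B;t_0}$ at $\yy$.
\end{proposition}

Nothing else will be quoted. The next two lemmas are known, and we include their
proofs. For an edge $t_0\edge{k}t_1$, let $\uu'$ denote the result of applying
\eqref{eq:y-mutation} to $\uu$ with the ordinary addition:
\begin{equation}
\label{eq:u-mutation}
u'_k=u_k^{-1},\qquad u'_j=u_j\,u_k^{[b_{k,j}]_+}(1+u_k)^{-b_{k,j}}\quad(j\ne k).
\end{equation}

\begin{lemma}
\label{lem:change}
Let $F=F_{\ell;t}^{B;t_0}$ and $\g=(g_1,\dots,g_n)=\g_{\ell;t}^{B;t_0}$.
\begin{enumerate}
\item Let $t_0\edge{k}t_1$, and let $F'$ and $\g'=(g'_1,\dots,g'_n)$ correspond to
the same $\ell$ and $t$, with $(B;t_0)$ replaced by $(\mu_k(B);t_1)$. There is an
integer $p$ such that
\begin{gather}
\label{eq:g-change}
g'_k=-g_k,\qquad g'_j=g_j+[-b_{j,k}]_+g_k+p\,b_{j,k}\quad(j\ne k),\\
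\label{eq:F-change}
F'(\uu')=u_k^{-p}(1+u_k)^{g_k}F(\uu).
\end{gather}
\item There is a vector $\qq\in\Z^n$ such that
$F(\uu)=\uu^{\qq}F_{\ell;t}^{-B;t_0}(\uu^{-1})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\PP$ be the group of Laurent monomials in indeterminates $y_1,\dots,y_n$,
with $\oplus$ taking the minimum of each exponent, and place $(\xx,\yy,B)$ at
$t_0$. The $2n$ elements $x_i,\hat y_i$ are algebraically independent over $\Q$,
and each element of $\PP$ has the form $\yy^{\qq}=\hat\yy^{\qq}\xx^{-B\qq}$.

(1) Computing $x_{\ell;t}$ by Proposition~\ref{pr:separation} from $t_0$ and from
$t_1$, we get
$$\xx^{\g}F(\hat\yy)=\hat\yy^{\qq}\xx^{-B\qq}\,(\xx')^{\g'}F'(\hat\yy')$$
for some $\qq\in\Z^n$. Here
$x'_k=x_k^{-1}(1+\hat y_k)\prod_ix_i^{[-b_{i,k}]_+}$ by \eqref{eq:x-mutation}. So
each side is a Laurent monomial in $\xx$ times a rational function of $\hat\yy$,
and these two factors must agree separately. The second factors give
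$$F(\uu)=\uu^{\qq}(1+u_k)^{g'_k}F'(\uu').$$
By Proposition~\ref{pr:laurent} and \eqref{eq:u-mutation}, both $F(\uu)$ and
$F'(\uu')$ are polynomials over $\Q(u_k)$ in the variables $u_j$ with $j\neq k$,
and are divisible by none of them. Hence $\qq=p\,\e_k$ for some $p$. The first
factors now give $g_k=-g'_k$ and $g_j=g'_j+[-b_{j,k}]_+g'_k-p\,b_{j,k}$ for
$j\neq k$. This proves \eqref{eq:g-change} and \eqref{eq:F-change}.

(2) The operation $(\xx,\yy,B)\mapsto(\xx,\yy^{-1},-B)$ commutes with mutations by
\eqref{eq:y-mutation} and \eqref{eq:x-mutation}, so it preserves $x_{\ell;t}$. It
replaces $\hat\yy$ by $\hat\yy^{-1}$. Compare the two resulting expressions for
$x_{\ell;t}$ as in (1).
\end{proof}

Call a triple $(B;t_0,t)$ \emph{admissible} if the columns of $C_s^{B;t_0}$ are
sign-coherent for every vertex $s\neq t$ on the path from $t_0$ to $t$. No
condition is imposed at $t$ itself.

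\begin{lemma}[{cf.\ \cite[Section~2]{nz}}]
\label{lem:duality}
If $(B;t_0,t)$ is admissible, then
$$\det G_t=\det C_t=\pm1,\qquad G_t^{T}DC_t=D.$$
\end{lemma}

\begin{proof}
Both claims hold at $t_0$. Let $s\edge{j}s'$ be a step of the path towards $t$,
and choose $\eps$ so that $\eps\cc_{j;s}$ is nonnegative. Then the last term of
\eqref{eq:g-rec} vanishes. Thus $G_{s'}=G_sE$, where $E$ is the identity matrix
with its $j$-th column replaced by $-\e_j+\sum_i[-\eps b_{i,j}(s)]_+\e_i$. Note
that $E^2$ is the identity and $\det E=-1$. By \eqref{eq:B-mutation},
$$\cc_{j;s'}=-\cc_{j;s},\qquad
\cc_{i;s'}=\cc_{i;s}+[\eps b_{j,i}(s)]_+\,\cc_{j;s}\quad(i\ne j).$$
Since $d_jb_{j,i}(s)=-d_ib_{i,j}(s)$, this says that $C_{s'}=C_sD^{-1}E^TD$. Both
claims therefore pass from $s$ to $s'$.
\end{proof}

\section{$F$-polynomials on the coordinate axes}
\label{sec:axes}

For a polynomial $F(u_1,\dots,u_n)$, let $F|_k$ be the polynomial in one variable
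$z$ obtained by setting $u_k=z$ and $u_i=0$ for $i\ne k$. By
\eqref{eq:u-mutation}, this substitution makes $u'_i=0$ for $i\neq k$. So
\eqref{eq:F-change} specializes to
\begin{equation}
\label{eq:axis-change}
F'|_k(z^{-1})=z^{-p}(1+z)^{g_k}\,F|_k(z).
\end{equation}

\begin{theorem}
\label{th:axis}
Let $(B;t_0,t)$ be admissible, and let $(\gamma_1,\dots,\gamma_n)$ be the $k$-th
row of $G_t^{B;t_0}$. Then this row is sign-coherent, and
\begin{equation}
\label{eq:axis}
F_{\ell;t}^{B;t_0}|_k=(1+z)^{[-\gamma_\ell]_+}\qquad(\ell=1,\dots,n).
\end{equation}
\end{theorem}

\begin{proof}
Fix $k$ and abbreviate $f_\ell=F_{\ell;t}|_k$. We work with the following property
of the vertex $t$:
\begin{equation}
\label{eq:delta}
\text{there is $\delta\in\{0,1\}$ such that $f_\ell=(1+z)^{-\delta\gamma_\ell}$
for all $\ell$.}
\end{equation}

\smallskip

\noindent{\bf Step 1.} We show that \eqref{eq:delta} implies both assertions of
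the theorem at~$t$. If $\delta=1$, then $\gamma_\ell\le0$ for all $\ell$, since
$f_\ell$ is a polynomial. If $\delta=0$, then $f_\ell=1$. In this case
\eqref{eq:axis-change} shows that $z^{-p}(1+z)^{\gamma_\ell}$ is a polynomial in
$z^{-1}$. It has no pole at $z=-1$, so $\gamma_\ell\ge0$ for all $\ell$. In both
cases the row is sign-coherent and $-\delta\gamma_\ell=[-\gamma_\ell]_+$.

\smallskip

\noindent{\bf Step 2.} We prove \eqref{eq:delta} by induction along the path. At
$t_0$ it holds with $\delta=0$. Suppose that $(B;t_0,t')$ is admissible, that
$t\edge{j}t'$ is the last edge of the path to $t'$, and that \eqref{eq:delta}
holds at $t$. We use primes for the data at $t'$; only $\gamma_j$ and $f_j$
change. Put $\cc=\cc_{j;t}$, and choose $\eps$ so that $\eps\cc$ is nonnegative.
Then \eqref{eq:g-rec} and \eqref{eq:F-rec} yield
\begin{align}
\label{eq:gamma-rec}
\gamma_j+\gamma'_j&=\sum_i[-\eps b_{i,j}(t)]_+\,\gamma_i,\\
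\label{eq:f-rec}
f_jf'_j&=\prod_if_i^{[-\eps b_{i,j}(t)]_+}
+(\uu^{\eps\cc})|_k\prod_if_i^{[\eps b_{i,j}(t)]_+}.
\end{align}

Assume first that $\cc$ is not a multiple of $\e_k$. Then $(\uu^{\eps\cc})|_k=0$.
Substituting \eqref{eq:delta} into \eqref{eq:f-rec} and using
\eqref{eq:gamma-rec}, we get $f_jf'_j=(1+z)^{-\delta(\gamma_j+\gamma'_j)}$. So
\eqref{eq:delta} holds at $t'$ with the same~$\delta$.

Now assume that $\cc$ is a multiple of $\e_k$. We apply Lemma~\ref{lem:duality} at
$t$. Since $\det C_t=\pm1$, we have $\cc=\eps\e_k$. The $j$-th column of the
identity $G_t^TDC_t=D$ then reads $\eps d_k(\gamma_1,\dots,\gamma_n)^T=d_j\e_j$.
Since $\det G_t=\pm1$, it follows that
$$\gamma_j=\eps,\qquad \gamma_i=0\quad(i\ne j).$$
By Step~1, $f_j=(1+z)^{[-\eps]_+}$ and $f_i=1$ for $i\ne j$. As $b_{j,j}(t)=0$,
the relations \eqref{eq:gamma-rec} and \eqref{eq:f-rec} become $\gamma'_j=-\eps$
and $f_jf'_j=1+z$. Hence $f'_j=(1+z)^{[\eps]_+}$, and \eqref{eq:delta} holds at
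$t'$ with $\delta=[\eps]_+$.
\end{proof}

\begin{example}
For $B=\left[\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right]$ there are five
$\g$-vectors. The table lists them with their $F$-polynomials and the restrictions
to the two axes.
$$
\begin{array}{c|ccccc}
\g & (1,0) & (0,1) & (0,-1) & (-1,0) & (-1,1)\\
\hline
F & 1 & 1 & 1+u_2 & 1+u_1+u_1u_2 & 1+u_1\\
F|_1 & 1 & 1 & 1 & 1+z & 1+z\\
F|_2 & 1 & 1 & 1+z & 1 & 1
\end{array}
$$
\end{example}

Theorem~\ref{th:axis} identifies the integer $p$ of Lemma~\ref{lem:change}. To put
the outcome in the required form, we use the identities
\begin{equation}
\label{eq:three-forms}
[-b]_+g+b\,[g]_+=[b]_+g-b\min(g,0)=[b]_+[g]_+-[-b]_+[-g]_+.
\end{equation}
Each of the three expressions is $[b]_+g$ for $g\ge0$ and $[-b]_+g$ for $g\le0$.

\begin{corollary}
\label{cor:transition}
In Lemma~\ref{lem:change}(1), suppose that $(B;t_0,t)$ and $(\mu_k(B);t_1,t)$ are
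both admissible. Then $p=[g_k]_+$, and $\g'$ is given by \eqref{eq:g-rule}.
\end{corollary}

\begin{proof}
By \eqref{eq:axis} and the equality $g'_k=-g_k$, the identity
\eqref{eq:axis-change} reads
$$(1+z^{-1})^{[g_k]_+}=z^{-p}(1+z)^{[g_k]_+}.$$
So $p=[g_k]_+$, and \eqref{eq:three-forms} turns \eqref{eq:g-change} into
\eqref{eq:g-rule}.
\end{proof}

\section{Sign-coherence of $\cc$-vectors}
\label{sec:signs}

\begin{theorem}
\label{th:c-signs}
The columns of $C_t^{B;t_0}$ are sign-coherent for all $B$, $t_0$ and $t$.
Consequently, every triple $(B;t_0,t)$ is admissible.
\end{theorem}

\begin{proof}
We use induction on the distance $m$ between $t_0$ and $t$, for all exchange
matrices and all pairs of vertices at once. The case $m=0$ is trivial, so let
$m\ge1$. By the induction hypothesis, every triple whose two vertices are at
distance \emph{at most $m$} is admissible.

Let $t_0,t_1,\dots,t_m=t$ be the path from $t_0$ to $t$. The transposed matrices
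$B(t_r)^T$ are skew-symmetrizable (by $D^{-1}$), and mutation commutes with
transposition. Consider the $\g$-vectors at $t_0$ with $t_r$ as the initial vertex:
$$H_r=G_{t_0}^{B(t_r)^T;\,t_r}\qquad(r=0,\dots,m).$$
All the triples $(B(t_r)^T;t_r,t_0)$ are admissible. So if $t_r\edge{k}t_{r+1}$,
then Corollary~\ref{cor:transition} and \eqref{eq:three-forms} show that each
column $(g_1,\dots,g_n)$ of $H_r$ is changed into the corresponding column of
$H_{r+1}$ by
$$g'_k=-g_k,\qquad
g'_j=g_j+[g_k]_+[b_{k,j}(t_r)]_+-[-g_k]_+[-b_{k,j}(t_r)]_+\quad(j\ne k).$$
By \eqref{eq:B-mutation}, this is also the rule that changes each row of
$C_{t_r}^{B;t_0}$ into the corresponding row of $C_{t_{r+1}}^{B;t_0}$. Since $H_0$
and $C_{t_0}^{B;t_0}$ are both the identity matrix, we conclude that
\begin{equation}
\label{eq:reversal}
C_t^{B;t_0}=H_m^T=\bigl(G_{t_0}^{B(t)^T;\,t}\bigr)^T.
\end{equation}
The rows of $H_m$ are sign-coherent by Theorem~\ref{th:axis}, and so are the
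columns of $C_t^{B;t_0}$.
\end{proof}

\section{Applications to the conjectures}
\label{sec:applications}

\begin{proof}[Proof of Theorem~\ref{th:main}]
By Theorem~\ref{th:c-signs}, the admissibility assumptions above are always
satisfied. Theorem~\ref{th:axis} gives Conjecture~\ref{con:signs}, and setting
$z=0$ in \eqref{eq:axis} gives Conjecture~\ref{con:constant}.
Lemma~\ref{lem:duality} gives Conjecture~\ref{con:basis}, and
Corollary~\ref{cor:transition} gives Conjecture~\ref{con:transition}. For
Conjecture~\ref{con:top}, apply Lemma~\ref{lem:change}(2). As
$F_{\ell;t}^{-B;t_0}$ is a polynomial with constant term $1$, the monomial
$\uu^{\qq}$ occurs in $F_{\ell;t}^{B;t_0}$ with coefficient $1$, and every other
monomial divides it.

Only Conjecture~\ref{con:separate} is left. For $s\in\TT_n$ we abbreviate
$\g^s_{i;t}=\g_{i;t}^{B(s);s}$ and $F^s_{i;t}=F_{i;t}^{B(s);s}$.

\smallskip

\noindent{\bf Step 1.} We construct the bijection $\sigma$. The map
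\eqref{eq:g-rule} is linear on each of the half-spaces $g_k\ge0$ and $g_k\le0$. By
Conjecture~\ref{con:signs}, one of these half-spaces contains all of
$\g^s_{1;t},\dots,\g^s_{n;t}$, and likewise for $t'$. Therefore
Conjecture~\ref{con:transition} has the following consequence:
\begin{equation}
\label{eq:transport}
\parbox{0.8\textwidth}{if a relation
$\sum_i\alpha_i\,\g^s_{i;t}=\sum_j\beta_j\,\g^s_{j;t'}$ with
$\alpha_i,\beta_j\ge0$ holds for one vertex $s$, then it holds for all $s$.}
\end{equation}
Taking $s=t'$ in the given relation, we get
$\sum_{i\in I}a_i\g^{t'}_{i;t}=\sum_{j\in I'}a'_j\e_j$. By
Conjecture~\ref{con:signs} there is no cancellation on the left. So for each
$i\in I$ we can write
$$\g^{t'}_{i;t}=\sum_{j\in I'}m_j\e_j=\sum_{j\in I'}m_j\,\g^{t'}_{j;t'}$$
with nonnegative integers $m_j$. By symmetry, the vectors $\g^t_{j;t'}$ with
$j\in I'$ have nonnegative integer entries too, and they are nonzero by
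Conjecture~\ref{con:basis}. Moving the last relation to $s=t$ by
\eqref{eq:transport} gives $\e_i=\sum_{j\in I'}m_j\,\g^t_{j;t'}$. Hence exactly
one $m_j$ is nonzero, and it equals $1$. Call its index $\sigma(i)$. By
\eqref{eq:transport},
\begin{equation}
\label{eq:same-g}
\g^s_{i;t}=\g^s_{\sigma(i);t'}\qquad\text{for all $s\in\TT_n$.}
\end{equation}
The map $\sigma:I\to I'$ is injective by Conjecture~\ref{con:basis}. The equality
$\sum_{i\in I}a_i\e_{\sigma(i)}=\sum_{j\in I'}a'_j\e_j$ then shows that it is
bijective and that $a_i=a'_{\sigma(i)}$.

\smallskip

\noindent{\bf Step 2.} We compare the $F$-polynomials. Fix $i\in I$ and put
$j=\sigma(i)$. Starting with $\uu(t_0)=\uu$ and applying \eqref{eq:u-mutation}
along the edges, with the matrices $B(s)$, we obtain a tuple $\uu(s)$ for each
$s\in\TT_n$. These substitutions are involutive and subtraction-free. So every
$\uu(s)$ freely generates the field $\Q(\uu)$, and the entries of all the other
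tuples are subtraction-free in $\uu(s)$.

By Corollary~\ref{cor:transition}, the factor $u_k^{-p}(1+u_k)^{g_k}$ in
\eqref{eq:F-change} is determined by the $\g$-vector. In view of
\eqref{eq:same-g}, the ratio
$$R=F^s_{i;t}(\uu(s))\big/F^s_{j;t'}(\uu(s))$$
is therefore independent of $s$. Put $P=F^{t'}_{i;t}$ and $Q=F^t_{j;t'}$. The
choices $s=t'$ and $s=t$ give
\begin{equation}
\label{eq:PQ}
R=P(\uu(t'))=Q(\uu(t))^{-1}.
\end{equation}

Let $\deg$ be the total degree in the variables $\uu(t')$, extended to rational
functions as the degree of the numerator minus that of the denominator. Let
$w_1,\dots,w_n$ be the degrees of the entries of $\uu(t)$. For a nonzero
polynomial $A$, let $\deg_wA$ be the maximum of $\sum_rw_rq_r$ over its monomials
$\uu^{\qq}$; this function takes products to sums. Leading terms cannot cancel in
a sum of subtraction-free elements, so $\deg A(\uu(t))=\deg_wA$ whenever $A$ has
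positive coefficients. Writing $Q=A_1/A_2$ with two such polynomials, we get
$$\deg Q(\uu(t))=\deg_wA_1-\deg_wA_2=\deg_wQ\ge0,$$
where the inequality holds because $Q$ has constant term~$1$. By \eqref{eq:PQ},
the polynomial $P$ has degree at most $0$. Its constant term is $1$, so $R=P=1$.
For $s=t_0$ this says that $F_{i;t}^{B;t_0}=F_{\sigma(i);t'}^{B;t_0}$. This
completes the proof of Conjecture~\ref{con:separate} and of
Theorem~\ref{th:main}.
\end{proof}

\begin{remark}
The recurrences for $\cc$-vectors and $\g$-vectors make sense for real
skew-symmetric matrices, and sign-coherence can fail for them; see
\cite[Section~3]{ay}. Any proof must therefore use the integrality of $B$. In the
proof of Theorem~\ref{th:axis} it enters through the Laurent phenomenon, and
through the fact that the rows and columns of an integer matrix of determinant
$\pm1$ are primitive vectors.
\end{remark}

\begin{thebibliography}{99}

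\bibitem{ay}
R.~Akagi and T.~Yurikusa,
Finiteness and completeness of $g$-fans for real-weighted quivers,
arXiv:2611.31946.

\bibitem{cao}
P.~Cao,
Linear independence of global monomials on positive spaces,
arXiv:2608.30907.

\bibitem{dwz2}
H.~Derksen, J.~Weyman and A.~Zelevinsky,
Quivers with potentials and their representations~II: applications to cluster
algebras, \emph{J. Amer. Math. Soc.} \textbf{23} (2010), 749--790.

\bibitem{ca1}
S.~Fomin and A.~Zelevinsky,
Cluster algebras~I: Foundations,
\emph{J. Amer. Math. Soc.} \textbf{15} (2002), 497--529.

\bibitem{ca4}
S.~Fomin and A.~Zelevinsky,
Cluster algebras~IV: Coefficients,
\emph{Compos. Math.} \textbf{143} (2007), 112--164.

\bibitem{fk}
C.~Fu and B.~Keller,
On cluster algebras with coefficients and 2-Calabi--Yau categories,
\emph{Trans. Amer. Math. Soc.} \textbf{362} (2010), 859--895.

\bibitem{ghkk}
M.~Gross, P.~Hacking, S.~Keel and M.~Kontsevich,
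Canonical bases for cluster algebras,
\emph{J. Amer. Math. Soc.} \textbf{31} (2018), 497--608.

\bibitem{lp}
F.~Li and J.~Pan,
Recurrence formula, positivity and polytope basis in cluster algebras via Newton
polytopes, arXiv:2201.01440.

\bibitem{nagao}
K.~Nagao,
Donaldson--Thomas theory and cluster algebras,
\emph{Duke Math. J.} \textbf{162} (2013), 1313--1367.

\bibitem{nakanishi-sync}
T.~Nakanishi,
Synchronicity phenomenon in cluster patterns,
arXiv:1906.12036.

\bibitem{nakanishi-book}
T.~Nakanishi,
\emph{Cluster algebras and scattering diagrams},
MSJ Memoirs \textbf{41}, Math. Soc. Japan, 2023; Part~II is arXiv:2103.16309.

\bibitem{nz}
T.~Nakanishi and A.~Zelevinsky,
On tropical dualities in cluster algebras,
in: \emph{Algebraic groups and quantum groups}, Contemp. Math. \textbf{565},
Amer. Math. Soc., 2012, 217--226.

\bibitem{plamondon}
P.-G.~Plamondon,
Cluster algebras via cluster categories with infinite-dimensional morphism spaces,
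\emph{Compos. Math.} \textbf{147} (2011), 1921--1954.

\end{thebibliography}

\end{document}
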